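# Automorphy lifting without residual hypotheses, and the modularity of elliptic curves over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an automorphy lifting theorem for polarized $n$-dimensional $p$-adic Galois representations, $p$ odd, with no hypothesis on the residual image. We deduce that every elliptic curve over every totally real field is modular. We also prove the odd, residually reducible case of the Fontaine–Mazur conjecture in parallel weight two over all totally real fields, for $p$ odd.

## 1. Introduction

Allen and Wake [AW] study modular lifts of mod 3 representations with prescribed local behaviour. They find a global obstruction of the kind first noticed by Serre, and ask what happens for other groups. Serre's obstruction arises for representations induced from $\mathbb Q(\sqrt{-3})$, exactly the irreducible mod 3 representations excluded from the Taylor–Wiles method. The underlying question is whether a small residual image can disturb the correspondence between Galois lifts and automorphic lifts. We show that it cannot, in the following sense: if one strongly irreducible lift with given local behaviour is automorphic, then all are. The main application is this.

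**Theorem A.** *Every elliptic curve over a totally real number field is modular.*

Throughout, $p$ is odd and $\iota:\overline{\mathbb Q}_p\cong\mathbb C$ is fixed. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$, and Frobenius elements are geometric. We write $E$ for a sufficiently large finite extension of $\mathbb Q_p$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. A representation is *strongly irreducible* if it is absolutely irreducible on every open subgroup.

**Definition.** Let $K$ be a finite extension of some $\mathbb Q_\ell$. Representations $\rho_0,\rho_1:G_K\to \mathrm{GL}_n(\overline{\mathbb Q}_p)$ are *linked* if, on some open subgroup $D\subset G_K$, both are isomorphic to specializations of a continuous representation $D\to\mathrm{GL}_n(B)$, where $B$ is a geometrically integral affinoid $E$-algebra. If $\ell=p$, we require all specializations to be semistable with the same labelled Hodge–Tate weights.

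Two points on a common geometric irreducible component of a local lifting ring (potentially semistable, if $\ell=p$) are linked; see Lemma 2.2. Thus the usual relation "connects" of [BLGGT] implies ours.

**Theorem B.** *Let $F$ be a CM field with complex conjugation $c$. Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbb A_F)$. Let $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbb Q}_p)$ be continuous and finitely ramified. Suppose that:*

1. *there is a perfect symmetric pairing with $\langle\rho(\sigma)x,\rho(c\sigma c)y\rangle=\epsilon^{1-n}(\sigma)\langle x,y\rangle$;*
2. *$\rho$ and $r_\iota(\pi)$ have isomorphic semisimplified reductions;*
3. *$\rho$ and $r_\iota(\pi)$ are strongly irreducible;*
4. *$\rho$ and $r_\iota(\pi)$ are linked at every finite place.*

*Then $\rho$ is automorphic.*

The residual representation is arbitrary, and may even be trivial. There is no ordinarity hypothesis and no relation between $p$ and $n$.

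**Theorem C.** *Let $F$ be totally real. Let $\rho:G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ be continuous, irreducible, totally odd, finitely ramified, and de Rham with Hodge–Tate weights $\{0,1\}$ at every embedding. If $\bar\rho$ is reducible, then $\rho$ arises from a Hilbert cusp form of parallel weight two.*

### Previous results

Theorem A was known over $\mathbb Q$ (Wiles, Taylor–Wiles, [BCDT]), real quadratic fields [FLS], cubic fields [DNS], quartic fields not containing $\sqrt5$ [Box], and special families such as the layers of cyclotomic $\mathbb Z_p$-extensions of $\mathbb Q$ [T3]. Over a given totally real field it was known outside finitely many $j$-invariants [FLS]. The remaining curves have small residual images.

For $\mathrm{GL}_2$ over totally real fields, the strongest lifting theorems with small residual image that I know are these.

* Skinner–Wiles [SW1] and Pan [Pan] treat reducible $\bar\rho$ whose splitting field is abelian over $\mathbb Q$, with $\rho$ ordinary or $p$ split.
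* Thorne [T2] treats certain residually dihedral representations.
* Dotto–Thorne [DT] treat ordinary $\rho$ with $\det\rho=\epsilon^{-1}$ and $\bar\rho^{ss}=\bar\chi_1\oplus\bar\chi_2$, where $\bar\chi_1\ne\bar\chi_2$ on $G_{F(\zeta_p)}$. They announce an argument removing this last condition. Theorem C removes both it and ordinarity in weight two.
* Thorne [T4] transfers modularity along a congruence modulo a sufficiently high power of $p$.

For $\mathrm{GL}_n$, theorems of the shape of Theorem B were known for adequate residual image [T1, BLGGT]. Residually reducible results such as [ANT] require ordinarity, a Steinberg place, and conditions on the residual constituents.

We do not treat $p=2$, and for $n>2$ we do not remove hypothesis (4).

### The method

We join $r_\iota(\pi)$ to $\rho$ by a family over an integral domain $A$. Modulo a fixed power of $p$, constructing the family is a finite embedding problem, which becomes solvable after soluble base change. Allowing ramification at Taylor–Wiles primes, we show that the remaining obstructions are killed by a power of $p$ *fixed before the base change*. Newton's method then gives the family to any precision. Finally, we construct an eigenform with coefficients in the family. It is nonzero at $r_\iota(\pi)$, hence nonzero, and this forces $\rho$ to be automorphic.

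Lifting up to bounded torsion is inspired by Fakhruddin–Khare–Patrikis [FKP]. Choosing Taylor–Wiles primes from the characteristic zero image follows Pan [Pan] and Newton–Thorne [NT], whose vanishing theorem is an essential input. Dotto–Thorne also use Taylor–Wiles directions to propagate modularity, by a different argument.

## 2. Three lemmas

A *soluble base change* replaces a totally real field by the top of a finite tower of totally real soluble Galois extensions. A CM extension of it is replaced by the compositum. Automorphy of a strongly irreducible polarized representation is insensitive to soluble Galois extensions of totally real or CM fields [BLGGT, Lemma 2.2.2].

By [CHT, Lemma 4.1.2], there is a soluble Galois extension with prescribed Galois completions at finitely many places, linearly disjoint from a given finite extension. We may therefore also keep surjective a given surjection from the Galois group onto a compact $p$-adic Lie group, because such a group has open Frattini subgroup.

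**Lemma 2.1.** *Let $K$ be totally real and $\varphi:G_K\to\Gamma$ a finitely ramified surjection onto a compact $p$-adic Lie group. Let $\tilde\Gamma\to\Gamma$ be a surjection of profinite groups whose kernel is a finite $p$-group. After a soluble base change, $\varphi$ lifts to a finitely ramified surjection $G_K\to\tilde\Gamma$.*

*Proof.* By induction we may assume that the kernel $V$ is an irreducible $\mathbb F_p[\Gamma]$-module. Build an infinite tower of soluble base changes which keep $\varphi$ surjective, and whose union $K_\infty$ has local degree divisible by $p^\infty$ at every finite place. Since $p$ is odd, $\mathrm{cd}_p\,G_{K_\infty}\le1$ [Ser, II.3.3, Proposition 9]. So the obstruction in $H^2(G_K,V)$ dies at a finite stage, and we obtain a lift. It is finitely ramified because $V$ is finite.

The group $H^1(G_K,V)$ is infinite: apply Poitou–Tate duality and the Euler characteristic formula, allowing ramification at more and more places split in $K(V,\mu_p)$. Only finitely many classes are unramified outside a given finite set. We may therefore twist our lift by a class ramified at a place where the lift is unramified. The new image meets $V$ nontrivially. It contains $V$ by irreducibility, so the new lift is surjective. ∎

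**Lemma 2.2.** *Let $X$ be a geometrically irreducible rigid space over $E$, admissibly covered by an increasing sequence of affinoids. After enlarging $E$, any two points of $X$ lift to rational points of a geometrically integral affinoid mapping to $X$.*

*Proof.* Replace $X=\bigcup X_m$ by its normalization and make the points $x_0,x_1$ rational. Let $Y_m$ be the connected component of $x_0$ in $X_m$. Then $\bigcup Y_m$ is open and closed, so it equals $X$, and $x_1\in Y_m$ for some $m$. This affinoid is normal and connected and has a rational point. Hence it is geometrically integral [Con, §3]. ∎

The lemma applies to components of local lifting rings, since their rigid generic fibres are irreducible [Con, Theorem 2.3.1].

The next lemma is a form of the classical argument with the Noether different.

**Lemma 2.3.** *Let $\Lambda\to R$ be a map of finite commutative $\mathcal O$-algebras and $x:R\to\mathcal O$ an $\mathcal O$-algebra map. Let $M$ be an $R$-module, finite free over $\Lambda$, with $M\otimes_{R,x}E\neq0$. If $\Omega_{R/\Lambda}\otimes_{R,x}\mathcal O$ has length at most $C$, then there is an $R$-linear map $\ell:M\to R$ with $\varpi^C\in x(\ell(M))$.*

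*Proof.* Let $\mathfrak d=\ker(R\otimes_\Lambda R\to R)$. The Fitting ideal of $\mathfrak d$ annihilates $\mathfrak d$, and maps onto the Fitting ideal of $\mathfrak d/\mathfrak d^2=\Omega_{R/\Lambda}$. So there is $\sum a_i\otimes b_i\in\mathrm{Ann}(\mathfrak d)$ such that $J=\sum a_ib_i$ satisfies $x(J)=\varpi^C$.

The map $M\to R\otimes_\Lambda M$, $m\mapsto\sum a_i\otimes b_im$, is $R$-linear for the action on the left factor. Taking coordinates in a $\Lambda$-basis $(m_j)$ of $M$ gives $R$-linear maps $\ell_j:M\to R$ with
$$Jm=\sum_j\ell_j(m)m_j .$$
Apply an $x$-semilinear surjection $M\to\mathcal O$, taking $m$ to be a preimage of $1$. This shows that $\varpi^C$ lies in the sum of the ideals $x(\ell_j(M))$ of $\mathcal O$, hence in one of them. ∎

## 3. Joining two representations by a family

Assume the hypotheses of Theorem B, and put $\rho_0=r_\iota(\pi)$ and $\rho_1=\rho$. Let $S$ be a finite set of finite places of $F^+$ containing the $p$-adic places, at least one other place, and all places at which $F$, $\rho_0$ or $\rho_1$ ramifies. After any base change, $S$ means the set of places above it.

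By a soluble base change we may assume that all places of $S$ split in $F$, that $4\mid[F^+:\mathbb Q]$, and that $\pi$ has Iwahori-fixed vectors everywhere. Then $F/F^+$ is unramified at all finite places. For a split place $v$ of $F^+$, let $G_v\subset G_F$ be a decomposition group.

### 3.1. Lattices and images

Let $\mathcal G_n=(\mathrm{GL}_n\times\mathrm{GL}_1)\rtimes\{1,\jmath\}$ be the smooth group scheme of [CHT, §2.1]. All homomorphisms $G_{F^+}\to\mathcal G_n(R)$ below have multiplier $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$, and $G_F$ is the preimage of the identity component. Such a homomorphism is the same as a representation of $G_F$ on $R^n$ with a pairing as in Theorem B(1) [CHT, Lemma 2.1.1]. On $G_F$ we identify it with that representation.

**Lemma 3.1.** *After conjugation, $\rho_0,\rho_1$ extend to $r_0,r_1:G_{F^+}\to\mathcal G_n(\mathcal O)$ with $r_0\equiv r_1\pmod\varpi$.*

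*Proof.* Both representations carry such pairings (for $\rho_0$, see [BLGGT, Theorem 2.1.1]). Each has a stable self-dual lattice $L$ [CHT, Lemma 2.1.5].

Let $W$ be a maximal totally isotropic subrepresentation of $L/\varpi$. Every subrepresentation of $W^\perp/W$ is nondegenerate, so $W^\perp/W$ is semisimple. A composition series of $W$, together with the orthogonal complements, thus gives a self-dual filtration with semisimple graded pieces. As $p$ is odd, this filtration is induced by a grading $L=\bigoplus L_j$ with $L_i\perp L_j$ unless $i+j=0$. Enlarge $E$ and choose $u\in E^\times$ of small nonzero valuation and suitable sign. Then $\bigoplus u^jL_j$ is stable and self-dual, and its reduction is the associated graded representation.

We may therefore assume that both reductions are semisimple, and identify them. The two residual pairings differ by a self-adjoint $G_F$-automorphism $t$. After enlarging $k$, it has a square root in $k[t]$, which carries one pairing to the other. Conjugate by a lift of this square root. ∎

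**Lemma 3.2.** *There are $\sigma_1,\dots,\sigma_{n^2}\in G_{F(\zeta_{p^\infty})}$ such that, for $i=0$ and $1$, each $\rho_i(\sigma_a)$ has distinct eigenvalues and these matrices form a basis of $M_n(E)$. There is $z\in G_F$ with $\rho_0(z),\rho_1(z)$ scalar and $\epsilon(z)\ne1$.*

*Proof.* The Lie algebra of $(\rho_0,\rho_1,\epsilon)(G_F)$ acts faithfully and semisimply, so it is reductive. Its centre acts by scalars in each $\rho_i$ and surjects onto the cyclotomic factor. Exponentiating gives $z$.

Let $H$ and $H_\infty$ be the identity components of the Zariski closures of the images of $G_F$ and $G_{F(\zeta_{p^\infty})}$ under $(\rho_0,\rho_1)$. Then $H$ is reductive, its centre acts by scalars in each $\rho_i$, and $H_\infty\supset H^{\rm der}$. Both $\rho_i$ have distinct Hodge–Tate weights. By Sen's theorem that the Hodge–Tate operator lies in the Lie algebra of the image over $\mathbb C_p$ [Sen], each projection of $H$ contains an element with distinct eigenvalues. The same follows for $H_\infty$. Each projection of $H_\infty$ is irreducible, so spans $M_n$. The required conditions therefore define nonempty open subsets of the irreducible variety $H_\infty^{n^2}$, in which the Galois elements are dense. ∎

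### 3.2. The base of the family

Put $b=\varpi$; this element stays fixed if $E$ is enlarged. Define $x_0,x_1:\mathcal O[[s]]\to\mathcal O$ by $x_0(s)=0$ and $x_1(s)=b$. Set
$$\gamma_a=\rho_0(\sigma_a)+\tfrac sb\big(\rho_1(\sigma_a)-\rho_0(\sigma_a)\big)\in\mathrm{GL}_n(\mathcal O[[s]]),$$
$$f=\det(\gamma_1,\dots,\gamma_{n^2})\prod_a\operatorname{disc}(\gamma_a)^3 .$$
Here the determinant has size $n^2$, and $\operatorname{disc}$ is the discriminant of the characteristic polynomial. Both $x_0(f)$ and $x_1(f)$ are nonzero.

Fix $h$ such that the Hodge–Tate weights of $\rho_0$ lie in $[-h,h]$. Call a module for the Galois group of a $p$-adic field *$h$-semistable* if it is a subquotient of a lattice in a semistable representation with weights in $[-h,h]$.

**Proposition 3.3.** *After enlarging $E$, there are an integer $\kappa\geq1$, a complete Noetherian local domain $(A,\mathfrak m)$, a local map $\mathcal O[[s]]\to A$, and extensions $x_0,x_1:A\to\mathcal O$, with the following properties.*

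1. *Some power of $s$ lies in $pA$.*
2. *Both $f$ and $\epsilon(z)-1$ divide $p^\kappa$ in $A$, and the characteristic polynomials of the $\gamma_a$ split over $A$.*
3. *Every decomposition group above $S$ has an open subgroup $D$ with a **good lift**. This means a continuous $\varrho:D\to\mathrm{GL}_n(A)$ with $x_i\varrho=\rho_i|_D$ and with finite image modulo each power of $p$. At $p$-adic places we also require $\varrho$ and $\varrho^\vee\epsilon^{1-n}$ to be $h$-semistable modulo each power of $\mathfrak m$.*

*Proof.* Over the locus $f\neq0$ in the open unit disc, consider the finite étale cover ordering the eigenvalues of all the $\gamma_a$. Let $X_0$ be a geometric component, and lift $x_0,x_1$ to it. For $v\in S$, let $B_v$ be the affinoid algebra linking $\rho_0|_{G_v}$ and $\rho_1|_{G_v}$. The space
$$X_0\times\prod_{v\in S}\big(\operatorname{Sp}B_v\times\mathrm{GL}_n^{\rm an}\big)$$
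is a product of geometrically irreducible spaces, so is geometrically irreducible [Duc]. Conjugate the family at $v$ by the tautological matrix on the corresponding $\mathrm{GL}_n^{\rm an}$. We can then extend $x_i$ to a point of the product where each local family equals $\rho_i$ exactly. Lemma 2.2 gives an affinoid domain $B$ carrying all these data.

On a small enough open subgroup $D$, each local family takes values in $1+p^2M_n(B^\circ)$. The group $D$ is topologically finitely generated. Write the images of its generators as $1+pU$. For large $j$ and $\kappa$, the elements
$$s,\qquad s^j/p,\qquad p^\kappa/f,\qquad\text{the entries of the matrices }U$$
are topologically nilpotent in $B$. Take the image in $B$ of the power series ring over $\mathcal O$ on these finitely many elements, and adjoin the eigenvalues of the $\gamma_a$. The resulting ring $A$ is a domain, finite over a complete Noetherian local ring, so is itself complete Noetherian local. Properties (1) and (2) hold for large $\kappa$.

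As $A$ is compact, each local family takes values in $1+pM_n(A)$. Modulo a power of $p$, this group is nilpotent of finite exponent, so the image of $D$ is finite. The kernels of the specializations of $A$ at the points of $\operatorname{Sp}B$ have zero intersection. By compactness, finitely many of them have intersection inside $\mathfrak m^N$. This gives $h$-semistability.

Finally, for $g\in G_F$, a good lift on $D$ gives one on $gDg^{-1}$ by conjugating with a lift of $(\rho_0(g),\rho_1(g))$ to $\mathrm{GL}_n(A)$. ∎

The ring $A$ and the integer $\kappa$ are now fixed for good. Put
$$I=\ker x_0\cap\ker x_1,\qquad A_m=A/p^mI,\qquad e=3\kappa+1,\qquad m_0=6\kappa+1.$$
The pair $(r_0,r_1)$ is a homomorphism to $\mathcal G_n(A/I)$. Since $A/I$ is torsion-free,
$$A_m\hookrightarrow A/p^m\times A/I.\tag{3.1}$$

### 3.3. An approximate family

**Proposition 3.4.** *After a soluble base change, there is a continuous lift $r':G_{F^+,S}\to\mathcal G_n(A_{m_0})$ of $(r_0,r_1)$, with finite image modulo $p^{m_0}$, such that:*

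1. *for $v\in S$, the restriction $r'|_{G_v}$ is the reduction of a good lift $\varrho_v:G_v\to\mathrm{GL}_n(A)$;*
2. *each set $\Sigma_a=\{\sigma\in G_F:\epsilon(\sigma)=1,\ r'(\sigma)=\gamma_a\}$ is nonempty;*
3. *some $z'\in G_F$ has $r'(z')$ scalar and $\epsilon(z')=\epsilon(z)$.*

*Proof.* Let $A'$ be the image of $\mathcal O[[s]]$ in $A_{m_0}$. Its image in $A/p^{m_0}$ is finite, so $A'\to A/I$ has finite kernel by (3.1). Let $\Gamma$ be the image of $(r_0,r_1,\epsilon)$. Let $\tilde\Gamma\subset\mathcal G_n(A')\times\mathbb Z_p^\times$ consist of all lifts of elements of $\Gamma$ with multiplier given by $\mu$. Then $\tilde\Gamma\to\Gamma$ is surjective, with kernel a finite $p$-group. Lemma 2.1 gives a surjection $(r',\epsilon)$ onto $\tilde\Gamma$. Surjectivity implies (2) and (3).

At each $v\in S$, both $r'$ and a good lift are trivial modulo $p^{m_0}$ on some open subgroup. By (3.1) they agree there in $A_{m_0}$. Outside $S$, the map $r'$ ramifies at finitely many places, with finite inertial image. Make one more soluble base change which shrinks the decomposition groups at $S$ accordingly, kills this extra ramification, and keeps $(r',\epsilon)$ surjective. At conjugate places, conjugate the good lifts by lifts of values of $r'$. ∎

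The field $F$ is now fixed until the end of §4.

### 3.4. Taylor–Wiles primes

Let $V=M_n(I/p^eI)$, with the adjoint action of $G_{F^+,S}$ through $r'$. Let $V^*=\mathrm{Hom}_{\rm cts}(V,\mu_{p^\infty})$. An open subgroup of $G_{F^+,S}$ acts trivially on $V^*$, and its abelianization modulo $p^e$ is finite. Hence there is a finite quotient $\Gamma'$ of $G_{F^+,S}$ through which $r'\bmod p^{m_0}$ and *all* continuous cocycles $G_{F^+,S}\to V^*$ factor.

Let $N\ge m_0$. For each $a$, and each element of the image of $\Sigma_a$ in $\Gamma'$, choose a place $q\notin S$ of $F^+$ such that:

* $q$ splits in $F$, and $\mathbf Nq\equiv1\pmod{p^{N+e}}$;
* a Frobenius element $\phi_q\in G_q$ maps to the given element of $\Gamma'$.

Chebotarev's theorem provides distinct such places. They form a set $Q=Q_N$ **whose size is independent of $N$**.

Lift $r'(\phi_q)$ to $\gamma_q\in\mathrm{GL}_n(A)$. Then $\gamma_q\equiv\gamma_a\pmod{p^{m_0}}$, so $d=\operatorname{disc}(\gamma_q)$ is a unit multiple of $\operatorname{disc}(\gamma_a)$. Since $m_0>2\kappa$, Hensel's lemma shows that $\gamma_q$ has distinct eigenvalues $\alpha_{q,1},\dots,\alpha_{q,n}\in A$. The algebra $C_q=A[\gamma_q]$ is free of rank $n$ over $A$. We have
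$$p^\kappa M_n(A)\subset\sum_aA\gamma_a,\qquad p^\kappa M_n(A)\subset C_q+(\mathrm{Ad}\,\gamma_q-1)M_n(A).\tag{3.2}$$
The first inclusion follows from $f\mid p^\kappa$. For the second, let $e_j\in d^{-1}C_q$ be the eigenprojectors and write $X=\sum e_iXe_j$. We have $e_iXe_i=\mathrm{tr}(e_iX)e_i$ and $(\alpha_{q,i}-\alpha_{q,j})e_iXe_j=[\gamma_q,e_iXe_j]$. So $d^3X$ lies in the right side.

Put $G=G_{F^+,S\cup Q}$. Let $H^2_c(V)$ be the group of pairs $(o,(b_v)_{v\in S\cup Q})$, with
$$o\in Z^2(G,V),\qquad b_v\in C^1(G_v,V),\qquad o|_{G_v}=db_v,$$
modulo the pairs $(du,(u|_{G_v}-dw_v))$ with $u\in C^1(G,V)$ and $w_v\in V$. All cochains are continuous.

By Poitou–Tate duality [Nek, §5.4], $H^2_c(V)$ is Pontryagin dual to $H^1(G,V^*)$. Up to sign, the maps $H^1(G_v,V)\to H^2_c(V)$ are dual to restriction. (For our compact $V$, pass to the limit over the finite modules $V/\mathfrak m^jV$.)

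Let $V_q=C_q\otimes_AI/p^eI$, with trivial $G_q$-action. It maps equivariantly to $V$.

**Lemma 3.5.** *The cokernel of $\bigoplus_{q\in Q}H^1(G_q,V_q)\to H^2_c(V)$ is killed by $p^{3\kappa}$.*

*Proof.* An element of the dual of this cokernel is represented by a cocycle $y:G\to V^*$ such that $y(g)$ kills the image of $V_q$, for every $q\in Q$ and $g\in G_q$.

Let $\tau$ lie in the inertia group at $q$. Since $\mathbf Nq\equiv1\pmod{p^e}$, the element $y(\tau)$ is fixed by $\phi_q$. So it also kills $(\mathrm{Ad}\,\gamma_q-1)V$. By (3.2), $p^\kappa y(\tau)=0$. Thus $y'=p^\kappa y$ factors through $G_{F^+,S}$, and hence through $\Gamma'$.

By the choice of $Q$, the element $y'(\sigma)$ kills $I\gamma_a$ for every $\sigma\in\Sigma_a$. If $g\in\ker(r',\epsilon)$, then $g\sigma\in\Sigma_a$ and $y'(g\sigma)=y'(g)+y'(\sigma)$. So $y'(g)$ kills every $I\gamma_a$. By (3.2), $p^{2\kappa}y$ vanishes on $\ker(r',\epsilon)$.

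The image of $z'$ is central in $(r',\epsilon)(G_F)$ and acts on $V^*$ by $\epsilon(z)$. A central element acts trivially on cohomology. Hence $(\epsilon(z)-1)p^{2\kappa}y$ is a coboundary on $G_F$. Restriction to $G_F$ is injective because $p$ is odd, so $p^{3\kappa}[y]=0$. ∎

### 3.5. Newton's method

**Proposition 3.6.** *For each $N\geq m_0$ there is a continuous lift $r^{(N)}:G_{F^+,S\cup Q_N}\to\mathcal G_n(A_N)$ of $(r_0,r_1)$ such that:*

1. *for $v\in S$, the restriction $r^{(N)}|_{G_v}$ is conjugate to $\varrho_v$ over $A_N$;*
2. *for $q\in Q_N$, there are characters $\chi_{q,j}:G_q\to A_N^\times$ with $\det(X-r^{(N)}(g))=\prod_j(X-\chi_{q,j}(g))$ on $G_q$. Modulo $I$, the character $\chi_{q,j}$ is unramified and sends $\phi_q$ to $\alpha_{q,j}$.*

*Proof.* A *solution over $A_m$* consists of continuous homomorphisms
$$r:G\to\mathcal G_n(A_m),\qquad\varrho_q:G_q\to(C_q\otimes_AA_m)^\times\quad(q\in Q),$$
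and matrices $g_v\in\mathrm{GL}_n(A_m)$ such that $r|_{G_v}=g_v\varrho_vg_v^{-1}$ for all $v\in S\cup Q$. Over $A_{m_0}$ we have the initial solution $r=r'$, $g_v=1$, with $\varrho_q$ unramified and $\varrho_q(\phi_q)=\gamma_q$.

Let $m_0\le m<N$. Suppose given a solution over $A_m$ which agrees with the initial one modulo $p^eI$. We construct a solution over $A_{m+1}$ agreeing with it modulo $p^{m-3\kappa}I$. Since $m-3\kappa\ge e$, the induction can then continue.

First lift each $\varrho_q$ to a homomorphism over $A_{m+e}$. It suffices to lift the images of $\phi_q$ and of a generator of tame inertia. The only relation required is that the latter be killed by $\mathbf Nq-1$. This holds because it lies in $1+pIC_q$, which has exponent dividing $p^{m+e}$ over $A_{m+e}$.

Lift the $g_v$ arbitrarily, and lift $r$ to a continuous map $\tilde r:G\to\mathcal G_n(A_{m+e})$ with multiplier $\mu$. Define $V$-valued cochains by
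$$\tilde r(\sigma)\tilde r(\tau)=(1+p^mo(\sigma,\tau))\,\tilde r(\sigma\tau),\qquad \tilde r|_{G_v}=(1+p^mb_v)\,g_v\varrho_vg_v^{-1}.$$
Then $do=0$ and $o|_{G_v}=db_v$. By Lemma 3.5, we can write
$$p^{3\kappa}o=du,\qquad p^{3\kappa}b_v=u|_{G_v}-dw_v+\theta_v,$$
where $\theta_q\in Z^1(G_q,V_q)$ for $q\in Q$, and $\theta_v=0$ for $v\in S$. Put $t=p^{m-3\kappa}$, so that multiplication by $t$ identifies $I/p^eI$ with $tI/p^{m+1}I$. Over $A_{m+1}$, define
$$r^+=(1-tu)\tilde r,\qquad g_v^+=(1+tw_v)g_v,\qquad\varrho_v^+=(1+t\theta_v)\varrho_v .$$

The ideal $tI$ has square zero in $A_{m+1}$, because $2(m-3\kappa)\geq m+1$. The defect of multiplicativity of $r^+$ is therefore $t(p^{3\kappa}o-du)=0$. As $g_v$ acts trivially on $V$,
$$r^+|_{G_v}=\big(1+t(\theta_v-dw_v)\big)g_v\varrho_vg_v^{-1}=g_v^+\varrho_v^+(g_v^+)^{-1}.$$
This is the required solution.

At $m=N$, let $\chi_{q,j}$ be the composite of $\varrho_q$ with the evaluation $C_q\to A$, $\gamma_q\mapsto\alpha_{q,j}$. ∎

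## 4. Proof of Theorem B

### 4.1. Automorphic forms

Let $\mathbf G$ be the definite unitary group over $F^+$ of the standard Hermitian form on $F^n$. Choose a level $U=\prod U_v$ which is hyperspecial outside $S$ and Iwahori at $S$. At one place of $S$ not above $p$, shrink $U_v$ to be torsion-free. For a level $U'\subset U$, let $\mathcal A(U')$ be the finite free $\mathcal O$-module of algebraic modular forms of that level and of the weight of $\pi$.

Let $U_0(Q)\subset U$ have Iwahori level at $Q=Q_N$. Let $U_1(Q)$ be the kernel of the diagonal map from $U_0(Q)$ onto the maximal $p$-quotient $\Delta_N$ of $\prod_{q\in Q}(k(q)^\times)^n$. Put $\Lambda_N=\mathcal O[\Delta_N]$.

We use the following standard facts, none of which involves the residual representation. See [NT, §§3–4] for this setting, [CHT, §3.3] for freeness, and [ACC+, §2.2] for the Hecke operators. Base change and local–global compatibility are in [Lab], [BLGGT, Theorem 2.1.1] and [Car].

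**(a)** The representation $\pi$ descends to $\mathbf G$ and contributes to $\mathcal A(U)$. An irreducible Galois representation attached to an automorphic representation of $\mathbf G$ is automorphic.

**(b)** The module $\mathcal A(U_1(Q))$ is free over $\Lambda_N$. The trace identifies its $\Delta_N$-coinvariants with $\mathcal A(U_0(Q))$.

**(c)** The algebra $\mathbb T^0$ generated by the unramified Hecke operators at split places outside $S\cup Q$ is reduced. Each of its $\overline{\mathbb Q}_p$-points has a semisimple representation $r$ of $G_{F,S\cup Q}$ with $r^c\cong r^\vee\epsilon^{1-n}$, semistable above $p$ with the weights of $\rho_0$. The coefficients of the characteristic polynomials of these representations generate $\mathbb T^0$.

**(d)** For $q\in Q$, there are characters $t_{q,1},\dots,t_{q,n}$ of the Weil group at $q$, with values in Hecke operators commuting with each other and with $\mathbb T^0$. On inertia they give the action of $\Delta_N$, via class field theory. The characteristic polynomial over $\mathbb T^0$ of an element $g$ of this Weil group is $\prod_j(X-t_{q,j}(g))$.

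**(e)** On $\mathcal A(U_0(Q))$, the operators $X_{q,j}=t_{q,j}(\phi_q)$ are the Bernstein generators of the Iwahori–Hecke algebra, up to a common scalar. Modulo $\mathbf Nq-1$, the standard elements $T_w$, $w\in S_n$, satisfy $T_wX_{q,j}=X_{q,w(j)}T_w$. The sum $\sum_wT_w$ is the trace to hyperspecial level at $q$.

Let $\mathbb T$ be generated by $\mathbb T^0$ and the values of the $t_{q,j}$. At $q$, the representation $\pi$ is an irreducible unramified principal series, so every ordering of its Frobenius eigenvalues occurs in its Iwahori invariants. Hence there is a character $x_0:\mathbb T\to\mathcal O$ attached to $\rho_0$, trivial on $\Delta_N$, with $x_0(X_{q,j})=x_0(\alpha_{q,j})$. Let $\mathfrak n$ be its maximal ideal and put $M_N=\mathcal A(U_1(Q))_{\mathfrak n}$. This module is free over the local ring $\Lambda_N$.

Define finite $\mathcal O$-algebras
$$R^0_N\subset R_N\subset\mathbb T_{\mathfrak n}\times A/\mathfrak m^N .$$
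The algebra $R_N^0$ is generated by the pairs of corresponding coefficients of characteristic polynomials of elements of $G_F$, taken from (c) and from $r^{(N)}$. The algebra $R_N$ is obtained by adjoining the pairs $(t_{q,j}(g),\chi_{q,j}(g))$.

On $R_N$, the maps $x_0$ from the two factors agree modulo $\varpi^N$. In particular, $R_N$ is local. It is a $\Lambda_N$-algebra. We use the first factor to define its action on $M_N$ and the character $x_0:R_N\to\mathcal O$.

There is a continuous determinant $D_N$ of $G_{F,S\cup Q}$ over $R_N^0$ [Che, Corollary 1.14], and it is conjugate self-dual. Write $T_N$ for its trace.

### 4.2. A uniform bound

We use the following three results.

* **Vanishing** [NT, main theorem]. If $\rho_0(G_{F(\zeta_{p^\infty})})$ is enormous, then $H^1_f(F^+,\mathrm{ad}\,\rho_0)=0$, with coefficients in $E$. Enormous means that each nonzero submodule of $M_n(E)$ pairs nontrivially with an eigenprojector of some element with distinct eigenvalues. This holds by Lemma 3.2.
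* **Effectivity** [NT, Proposition 2.7]. There is $k_0$, depending only on $\rho_0(G_F)$, with the following property. Take a continuous deformation of the determinant of $\rho_0$ to $\mathcal O\oplus\eta E/\mathcal O$, where $\eta^2=0$. After its $\eta$-part is multiplied by $p^{k_0}$, it comes from a continuous lift of $\rho_0$.
* **Limits** [Liu]. A finite free $\mathbb Z_p$-representation all of whose finite quotients are $h$-semistable becomes semistable after inverting $p$.

**Proposition 4.1.** *The length of $\Omega_{R_N/\Lambda_N}\otimes_{R_N,x_0}\mathcal O$ is bounded independently of $N$.*

*Proof.* We bound the number of generators and then the exponent.

*Generators.* The determinant $D_N$ factors through the Galois group over $F$ of the maximal pro-$p$ extension of $F(\bar\rho_0)$ unramified outside $S\cup Q_N$ [Che, Lemma 3.8]. Since $|Q_N|$ is constant, class field theory bounds the number of generators of this group. Thus $R_N^0$ is a quotient of one of finitely many universal deformation rings of determinants of a fixed finitely generated free profinite group. These rings are Noetherian [Che, Proposition 3.7]. Finally, $R_N$ is generated over $R_N^0\otimes\Lambda_N$ by $n|Q_N|$ Frobenius eigenvalues.

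*Reduction to $R_N^0$.* It remains to bound the orders of the $\Lambda_N$-derivations $\delta:R_N\to E/\mathcal O$ at $x_0$. If $\delta$ vanishes on $R_N^0$, then differentiating the characteristic equation of $\phi_q$ shows that $p^\kappa\delta=0$. So it suffices to bound the order of $\delta|_{R_N^0}$.

*Removing ramification at $Q_N$.* By effectivity, $(x_0+\eta p^{k_0}\delta)\circ D_N$ is the determinant of a representation $(1+\eta\xi)\rho_0$ of $G_{F,S\cup Q_N}$. Let $\tau$ lie in the inertia group at $q$, and put $\gamma=\rho_0(\phi_q)$.

By (d) and Proposition 3.6(2), the element $T_N(\tau\phi_q^i)-T_N(\phi_q^i)$ lies in the ideal of $R_N$ generated by the augmentation ideal of $\Lambda_N$. The derivation $\delta$ kills this ideal. Hence $\mathrm{tr}(\xi(\tau)\gamma^i)=0$ for all $i$. The tame relation shows that $\xi(\tau)$ is also orthogonal to $(\mathrm{Ad}\,\gamma-\mathbf Nq)M_n(\mathcal O)$. Since $\mathbf Nq\equiv1\pmod{p^{\kappa+1}}$, (3.2) and Nakayama's lemma give
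$$p^\kappa M_n(\mathcal O)\subset\mathcal O[\gamma]+(\mathrm{Ad}\,\gamma-\mathbf Nq)M_n(\mathcal O).$$
So $p^\kappa\xi(\tau)=0$. Therefore $(x_0+\eta\delta')\circ D_N$ factors through $G_{F,S}$, where $\delta'=p^{k_0+\kappa}\delta|_{R_N^0}$.

*Passing to a limit.* Suppose the orders are unbounded. Then there is a sequence of such $\delta'$ with images $\varpi^{-m}\mathcal O/\mathcal O\cong\mathcal O/\varpi^m$, where $m\to\infty$. They give determinants of $G_{F,S}$ over $(\mathcal O/\varpi^m)[\eta]$ whose $\eta$-parts are nonzero modulo $\varpi$. The universal deformation ring for $G_{F,S}$ is Noetherian, so a subsequence converges to a nonconstant deformation over $\mathcal O[\eta]$.

Since $\rho_0$ is absolutely irreducible, this deformation comes from a continuous representation $\rho':G_{F,S}\to\mathrm{GL}_n(E[\eta])$, unique up to conjugacy [Che, Theorem 2.22]. It is conjugate self-dual, so it defines a nonzero class in $H^1(G_{F^+,S},\mathrm{ad}\,\rho_0)$.

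*The limit is semistable.* For a function $T$ on $G_F$, let $\langle T\rangle$ be the $\mathcal O$-span of its right translates. If $T=\mathrm{tr}\,r$, the map
$$X\longmapsto\big(g\mapsto\mathrm{tr}(r(g)X)\big)\tag{4.1}$$
presents $\langle T\rangle$ as a quotient of the $\mathcal O$-span of $r(G_F)$, with $G_F$ acting by left multiplication. By (c), Proposition 3.6(1) and the definition of a good lift, $\langle T_N\rangle$ is therefore $h$-semistable at every place of $F$ above $p$.

Let $T'=\mathrm{tr}\,\rho'$, and let $L$ be the $\mathcal O$-span of $\rho'(G_F)$, a finite free $\mathcal O$-module. Since $\rho'(G_F)$ spans $M_n(E[\eta])$ over $E[\eta]$, the map (4.1) identifies $L$ with $\langle T'\rangle$. By compactness, each finite quotient of $L$ is a quotient of some $\langle T'\bmod\varpi^m\rangle$, and hence of some $\langle T_N\rangle$. Liu's theorem shows that $L[1/p]$ is semistable. So is $\rho'$, which is a quotient of a sum of copies of $L[1/p]$.

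Our class thus lies in $H^1_g$ at all $p$-adic places. The local components of $\pi$ are generic, so the local groups for $\mathrm{ad}\,\rho_0$ satisfy $H^1_g=H^1_f$ above $p$, and $H^1=H^1_f$ at the other places of $S$ [NT, §1]. We have produced a nonzero element of $H^1_f(F^+,\mathrm{ad}\,\rho_0)$, a contradiction. ∎

### 4.3. Moving from $x_0$ to $x_1$

Apply Lemma 2.3 and Proposition 4.1, and project to the second factor of $R_N$. We obtain $R_N$-linear maps
$$\ell_N:M_N\to A/\mathfrak m^N\qquad\text{with}\qquad\varpi^C\in x_0(\ell_N(M_N))\subset\mathcal O/\varpi^N,$$
where $C$ is independent of $N$.

Let $\mathfrak b_N\subset A$ be the preimage of the ideal generated by $\ell_N(M_N)$. Each ring $A/\mathfrak m^j$ is finite. After passing to a subsequence, there is therefore an ideal $\mathfrak b$ such that, for each $j$,
$$\mathfrak b_N+\mathfrak m^j=\mathfrak b+\mathfrak m^j\qquad(N\gg0).$$
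Then $\varpi^C\in x_0(\mathfrak b)$, so $\mathfrak b\neq0$. **Since $A$ is a domain**, the localization of $\mathfrak b$ at $\ker x_1$ is nonzero. By Nakayama's lemma, $\mathfrak b\otimes_{A,x_1}E\ne0$. Choose an $x_1$-semilinear surjection $\lambda:\mathfrak b\to\mathcal O$.

Fix $m$. By the Artin–Rees lemma, $\lambda(\mathfrak b\cap\mathfrak m^j)\subset\varpi^m\mathcal O$ for some $j$. For large $N$ in the subsequence we get a surjection
$$\psi:M_N\xrightarrow{\ \ell_N\ }(\mathfrak b+\mathfrak m^j)/\mathfrak m^j\cong\mathfrak b/(\mathfrak b\cap\mathfrak m^j)\xrightarrow{\ \lambda\ }\mathcal O/\varpi^m .$$
It is an eigenfunctional. The algebra $\mathbb T^0$ acts through the characteristic polynomials of $\rho_1$, the group $\Delta_N$ acts trivially, and $X_{q,i}$ acts by $\beta_{q,i}=x_1(\alpha_{q,i})$. By (b), we may regard $\psi$ as a surjective eigenfunctional on $\mathcal A(U_0(Q))$.

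Put $P=\prod_{q\in Q}\prod_{i\neq j}(X_{q,i}-\beta_{q,j})$. For every $w\neq1$ in $\prod_QS_n$, the polynomial $w(P)$ vanishes at $(\beta_{q,i})$. So (e) gives, for $\varphi\in\mathcal A(U_0(Q))$,
$$\psi\Big(\sum_wT_wP\varphi\Big)=\prod_{q\in Q}\prod_{i\ne j}(\beta_{q,i}-\beta_{q,j})\cdot\psi(\varphi).$$
The argument on the left lies in $\mathcal A(U)$. The scalar on the right divides $p^{\kappa|Q|}$, which is independent of $N$ and $m$. Thus the length of $\psi(\mathcal A(U))$ tends to infinity with $m$.

Let $T(g)$ denote the trace of $g\in G_F$ in the Hecke algebra of level $U$. By Chebotarev's theorem, it is the restriction of the corresponding element of $\mathbb T^0$. We have shown that the fixed, finitely generated $\mathcal O$-module
$$\mathcal A(U)\Big/\sum_{g\in G_F}\big(T(g)-\mathrm{tr}\,\rho_1(g)\big)\mathcal A(U)$$
has quotients of unbounded length. It therefore has positive rank, and $\rho_1$ is attached to an eigenform on $\mathbf G$. By (a) and soluble descent, $\rho$ is automorphic over the original field. This proves Theorem B. ∎

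## 5. Weight two

Now let $F$ be totally real. Consider finitely ramified representations $G_F\to\mathrm{GL}_2(\overline{\mathbb Q}_p)$ of determinant $\epsilon^{-1}$ which are de Rham with weights $\{0,1\}$ at every embedding.

Call such a representation *multiplicative* at $v$ if its Weil–Deligne representation has nonzero monodromy. At a non-multiplicative $v\mid p$, call it *ordinary* if it has an unramified line on some open subgroup of $G_v$, and *supersingular* otherwise. This defines its *kind* at $v$, with two kinds for $v\nmid p$ and three for $v\mid p$. Kinds are unchanged by base change.

**Lemma 5.1.** *Two such representations of the same kind at $v$ are linked at $v$.*

*Proof.* We may pass to any open subgroup of $G_v$.

If $v\nmid p$ is not multiplicative, both become unramified with Frobenius congruent to $1$ modulo $p$. Interpolate the two Frobenius matrices linearly over the closed unit disc.

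In the multiplicative case, both become extensions of $\epsilon^{-1}$ by $1$. Interpolate the two cocycles linearly. For $v\mid p$, all these extensions are semistable by Kummer theory.

In the remaining cases, both become crystalline with trivial reduction. For trivial residual representation, the ordinary Barsotti–Tate lifts lie on one geometric component of the lifting ring, and the non-ordinary ones lie on another ([Kis, Corollary 2.5.16] and [Gee, Proposition 2.3]). Apply this to the duals, and use Lemma 2.2. ∎

**Theorem 5.2.** *Let $\rho$ be as above and strongly irreducible. Let $\pi$ be a non-CM Hilbert cusp form of parallel weight two and trivial central character, with $\bar r_\iota(\pi)^{ss}\cong\bar\rho^{ss}$. Suppose that $r_\iota(\pi)$ has the same kind as $\rho$ at each $v\mid p$, and is multiplicative wherever $\rho$ is. Then $\rho$ is modular.*

*Proof.* A two-dimensional irreducible representation with distinct Hodge–Tate weights is either strongly irreducible or induced from a quadratic extension. So $r_\iota(\pi)$ is strongly irreducible.

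Let $\Sigma$ be the set of multiplicative places of $\rho$. Let $\Sigma'$ be the set of other multiplicative places of $r_\iota(\pi)$; none of these divides $p$.

Suppose first that $\Sigma'$ is empty. Restrict to a CM quadratic extension, and use the symmetric pairing $\langle x,y\rangle=x\wedge\rho(c)y$. Lemma 5.1, Theorem B and quadratic descent give the result.

Otherwise, we remove $\Sigma'$ by the method of [SW2], working modulo $p^N$ to avoid CM forms. After a soluble base change, $[F:\mathbb Q]$ and $|\Sigma|$ are even, and $\pi$ is an unramified twist of Steinberg at $\Sigma\cup\Sigma'$ and unramified elsewhere.

Fix a place $w\nmid p$ outside $\Sigma\cup\Sigma'$. For $g_1,g_2\in G_F$ and a two-dimensional representation $r$, put
$$\Theta(r)=\big(\mathrm{tr}\,r([g_1^2,g_2^2])-2\big)\big((\mathrm{tr}\,r(\phi_w))^2-(1+\mathbf Nw)^2\big).$$
The Zariski closure of the image of $r_\iota(\pi)$ contains $\mathrm{SL}_2$, and $\pi_w$ is generic. We can therefore choose $g_1,g_2$ and $N$ with $\Theta(r_\iota(\pi))\not\equiv0\pmod{p^N}$.

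Make a further soluble base change which preserves the image of $r_\iota(\pi)$, splits $\Sigma\cup\{w\}$ completely, and achieves $\mathbf Nv\equiv1\pmod{p^N}$ for all $v\in\Sigma'$. Choose $w,g_1,g_2$ over the new field giving the same value of $\Theta$.

Let $D$ be the totally definite quaternion algebra whose finite ramification set is $\Sigma$. Consider $\mathcal O$-valued weight two forms on $D^\times/\mathbb G_m$. Take the level $U$ to be Iwahori at $\Sigma'$, a torsion-free congruence subgroup at $w$, and the image of the units of a maximal order elsewhere.

For $v\in\Sigma'$, let $\Delta_v$ be the quotient of $k(v)^\times$ of order $p^N$. Let $U'$ be the kernel of $U\to\Delta=\prod\Delta_v$, defined by the ratios of diagonal entries. Let $\mathbb T$ be the reduced Hecke algebra of level $U'$ generated by the $T_v$ for $v\notin\Sigma\cup\Sigma'\cup\{w\}$, including those with $v\mid p$. By Chebotarev's theorem, $\Theta$ defines an element of $\mathbb T$.

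Let $\mathfrak n$ be the maximal ideal of $\pi$. The module $M=\mathcal A(U')_{\mathfrak n}$ is free over $\mathcal O[\Delta]$. Hence
$$M'=M\Big/\sum_{v\in\Sigma'}\Big(\sum_{\delta\in\Delta_v}\delta\Big)M$$
is $\mathcal O$-free, and its $\Delta$-coinvariants are $\mathcal A(U)_{\mathfrak n}/p^N$. These surject onto $\mathcal O/p^N$, with $\mathbb T$ acting through $\pi$. So $\Theta$ acts nontrivially on $M'$. Some automorphic representation contributing to $M'[1/p]$ therefore has $\Theta\ne0$.

Its Galois representation is neither reducible nor induced, by the first factor of $\Theta$. Let $\pi'$ be its Jacquet–Langlands transfer, a non-CM cusp form. By local–global compatibility, it has the following properties.

* It is not multiplicative at $w$, by the second factor of $\Theta$.
* At $v\in\Sigma'$, it contains a nontrivial character of $\Delta_v$. This character has odd order, so $\pi'_v$ is a principal series and is not multiplicative.
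* It is multiplicative at $\Sigma$, and unramified at all remaining places.
* At $v\mid p$ outside $\Sigma$, its $T_v$-eigenvalue is a unit exactly when that of $\pi$ is. So it has the same kind as $\pi$ there.

Replacing $\pi$ by $\pi'$ reduces us to the case $\Sigma'=\emptyset$. ∎

### Proof of Theorem A

Let $\mathcal E/F$ be an elliptic curve. Curves with complex multiplication are modular, so assume $\mathcal E$ has none. By Serre's open image theorem, $\rho=H^1(\mathcal E_{\bar F},\overline{\mathbb Q}_5)$ is strongly irreducible. We use Wiles's 3–5 switch.

The curves $\mathcal E'$ with a symplectic isomorphism $\mathcal E'[5]\cong\mathcal E[5]$ are parametrized by an open subset of $\mathbb P^1_F$. The 3-torsion of this family has geometric monodromy $\mathrm{SL}_2(\mathbb F_3)$. Hilbert irreducibility with weak approximation [Eke] gives such an $\mathcal E'/F$ with the following properties.

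* The image of $G_F$ on $\mathcal E'[3]$ contains $\mathrm{SL}_2(\mathbb F_3)$.
* The invariant $j(\mathcal E')$ is as close as we wish to $j(\mathcal E)$ at all places above 5 and all places of bad reduction of $\mathcal E$.

The first property implies that $\mathcal E'$ has no complex multiplication, and that $\mathcal E'[3]$ is absolutely irreducible over $F(\zeta_3)$. An elliptic curve over a totally real field with the latter property is modular [FLS, Theorem 3]. Let $\pi$ correspond to $\mathcal E'$.

The kind of an elliptic curve at $v$ is a locally constant function of its $j$-invariant. By the second property, $\pi$ satisfies the hypotheses of Theorem 5.2 with $p=5$. Hence $\mathcal E$ is modular. ∎

### Proof of Theorem C

If $\rho$ is not strongly irreducible, it is induced from an algebraic Hecke character, and automorphic induction applies. So assume it is strongly irreducible.

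Write $\bar\rho^{ss}=\bar\chi_1\oplus\bar\chi_2$. The characters $\epsilon\det\rho$ and $\bar\chi_1^2$ are totally even and of finite order, so we can kill them by a soluble base change. After a quadratic twist, $\det\rho=\epsilon^{-1}$ and $\bar\rho^{ss}=1\oplus\bar\epsilon^{-1}$.

Let $\Sigma$ and $\Sigma_{ss}$ be the sets of multiplicative and supersingular places of $\rho$. Let $D$ be a totally definite quaternion algebra ramified at $\Sigma\cup\Sigma_{ss}$ and at one or two further finite places $u\nmid p$. Choose two more places $v_0,w\nmid p$, split in $D$, with $\mathbf Nv_0\equiv1\pmod p$.

On $D^\times/\mathbb G_m$, take a level $U$ which is pro-$p$ at $\Sigma_{ss}$, Iwahori at $v_0$, torsion-free at $w$, and given by maximal orders elsewhere. Choose a character $\chi$ of $U$ of order $p$ which is nontrivial on $U_v$ exactly for $v\in\Sigma_{ss}\cup\{v_0\}$.

Since $U$ acts freely and $\chi\equiv1\pmod\varpi$, the forms of level $U$ and character $\chi$ reduce onto all $k$-valued forms of level $U$. These include the constants, on which $T_v=1+\mathbf Nv$. The Deligne–Serre lemma gives an eigenform of character $\chi$ with $T_v\equiv1+\mathbf Nv$ at all places where $D$ is split and $U_v$ is maximal.

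Characters of $D_v^\times/F_v^\times$ are at most quadratic, so this eigenform has local components of dimension greater than one at $v_0$ and at $\Sigma_{ss}$. Its Jacquet–Langlands transfer $\pi$ is therefore cuspidal, and has the following properties.

* Its semisimplified residual representation is $1\oplus\bar\epsilon^{-1}$.
* It is multiplicative at $\Sigma$ and at the places $u$. In particular, it is not CM.
* It is supercuspidal at $\Sigma_{ss}$, hence supersingular there. Indeed, an ordinary line would be unique, hence $G_v$-stable, and would make the Weil–Deligne representation reducible.
* It is ordinary at the other places above $p$, where $T_v\equiv1$.

Theorem 5.2 and soluble descent complete the proof. ∎

## References

[ACC+] P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor, J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).

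[ANT] P. Allen, J. Newton, J. Thorne, *Automorphy lifting for residually reducible l-adic Galois representations, II*, Compos. Math. 156 (2020).

[AW] P. Allen, P. Wake, *Modular analogs of character formulas and minimal lifts of modular forms*, arXiv preprint, September 2025.

[BCDT] C. Breuil, B. Conrad, F. Diamond, R. Taylor, *On the modularity of elliptic curves over Q*, J. Amer. Math. Soc. 14 (2001).

[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[Box] J. Box, *Elliptic curves over totally real quartic fields not containing √5 are modular*, Trans. Amer. Math. Soc. 375 (2022).

[Car] A. Caraiani, *Monodromy and local-global compatibility for l = p*, Algebra Number Theory 8 (2014).

[Che] G. Chenevier, *The p-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, LMS Lecture Note Ser. 414 (2014).

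[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. Math. IHÉS 108 (2008).

[Con] B. Conrad, *Irreducible components of rigid spaces*, Ann. Inst. Fourier 49 (1999).

[DNS] M. Derickx, F. Najman, S. Siksek, *Elliptic curves over totally real cubic fields are modular*, Algebra Number Theory 14 (2020).

[DT] A. Dotto, J. Thorne, *On the modularity of residually reducible Galois representations of rank 2*, arXiv:2610.41764.

[Duc] A. Ducros, *Les espaces de Berkovich sont excellents*, Ann. Inst. Fourier 59 (2009).

[Eke] T. Ekedahl, *An effective version of Hilbert's irreducibility theorem*, Séminaire de Théorie des Nombres, Paris 1988–1989.

[FKP] N. Fakhruddin, C. Khare, S. Patrikis, *Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations*, Duke Math. J. 170 (2021).

[FLS] N. Freitas, B. Le Hung, S. Siksek, *Elliptic curves over real quadratic fields are modular*, Invent. Math. 201 (2015).

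[Gee] T. Gee, *A modularity lifting theorem for weight two Hilbert modular forms*, Math. Res. Lett. 13 (2006).

[Kis] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. 170 (2009).

[Lab] J.-P. Labesse, *Changement de base CM et séries discrètes*, in *On the stabilization of the trace formula*, International Press, 2011.

[Liu] T. Liu, *Torsion p-adic Galois representations and a conjecture of Fontaine*, Ann. Sci. ÉNS 40 (2007).

[Nek] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

[NT] J. Newton, J. Thorne, *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. 25 (2023); arXiv:1912.11265.

[Pan] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. 35 (2022).

[Sen] S. Sen, *Lie algebras of Galois groups arising from Hodge–Tate modules*, Ann. of Math. 97 (1973).

[Ser] J.-P. Serre, *Galois cohomology*, Springer, 1997.

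[SW1] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. Math. IHÉS 89 (1999).

[SW2] C. Skinner, A. Wiles, *Base change and a problem of Serre*, Duke Math. J. 107 (2001).

[T1] J. Thorne, *On the automorphy of l-adic Galois representations with small residual image*, J. Inst. Math. Jussieu 11 (2012).

[T2] J. Thorne, *Automorphy of some residually dihedral Galois representations*, Math. Ann. 364 (2016).

[T3] J. Thorne, *Elliptic curves over $\mathbb Q_\infty$ are modular*, J. Eur. Math. Soc. 21 (2019).

[T4] J. Thorne, *Towards the Fontaine–Mazur conjecture for GL(2)*, arXiv:2608.07186.
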